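# The sifting limit in large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\beta_\kappa$ be the sifting limit of the optimal sieve of dimension $\kappa$. We prove that
$$\beta_\kappa=2\kappa-(a_*+o(1))(\kappa/3)^{1/3}\qquad(\kappa\to\infty),$$
where $a_*\in(0.2,1.02)$ is defined by an extremal problem for entire functions. In particular $\beta_\kappa\sim2\kappa$, and $\beta_\kappa<2\kappa$ for all large $\kappa$. The proof treats the sifting limit as the threshold for the existence of positive quadratures with integer nodes for Poisson measures.

## 1. Introduction

A *density* is a multiplicative function $g$ on the squarefree integers with $0\le g(p)<1$. Put $P(z)=\prod_{p<z}p$ and $V(z)=\prod_{p<z}(1-g(p))$. Let $h$ be multiplicative with $h(p)=g(p)/(1-g(p))$.

A *lower-bound sieve of level $z^s$* is a real sequence $(\lambda_d)$, supported on $d\mid P(z)$, $d\le z^s$, such that $\theta(n)=\sum_{d\mid n}\lambda_d$ satisfies $\theta(1)\le1$ and $\theta(n)\le0$ for $1<n\mid P(z)$. Its *main term* is
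$$\sum_d\lambda_dg(d)=V(z)\sum_{n\mid P(z)}\theta(n)h(n).\tag{1}$$

The density has *dimension $\kappa$* if, for some $K$,
$$\prod_{z_1\le p<z_2}(1-g(p))^{-1}\le\Big(\frac{\log z_2}{\log z_1}\Big)^\kappa\Big(1+\frac K{\log z_1}\Big)\qquad(2\le z_1<z_2).\tag{2}$$
It is *$\kappa$-regular* if $g(p)\to0$ and $\sum_{p<x}g(p)\log p\sim\kappa\log x$. The density $g(p)=\kappa/(p+\kappa)$ has both properties.

The *sifting limit* $\beta_\kappa$ is the infimum of those $s$ for which there is $c>0$ with the following property. Every density of dimension $\kappa$ has, for all large $z$, a lower-bound sieve of level $z^s$ with $|\lambda_d|\le1$ and main term at least $cV(z)$.

### Previous results

It is known that $\beta_{1/2}=1$ and $\beta_1=2$ (see [FI]), and $2\kappa$ has been the natural guess since Selberg's lectures [S]. No value is known for $\kappa>1$.

For large $\kappa$, the Diamond–Halberstam–Richert sieve gives an upper bound of about $2.44\kappa$ [DH]. The best bounds I know are
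$$\Big(\frac2e-o(1)\Big)\kappa\le\beta_\kappa\le2\kappa+O(1).$$
The upper bound is Selberg's. His $\Lambda^2\Lambda^-$ sieve gives $2\kappa+\frac{19}{36}+o(1)$, and refinements lower the additive constant; see [S] and [Fr]. The lower bound is Brady's [B1], and improves a bound of Selberg by a factor of 2.

Selberg also posed a model problem in which all primes have the same size. Let $v_R$ be the supremum of those $v$ for which some polynomial $\Theta$ of degree at most $R$ satisfies
$$\Theta(0)=1,\qquad\Theta(n)\le0\ \ (n=1,2,\dots),\qquad\sum_{n\ge0}\Theta(n)\frac{v^n}{n!}>0.$$
Brady [B1] proved $d+cd^{1/3}\le v_{2d+1}\le d+O(\sqrt d)$, and suggested that a cube-root gain should also hold for $\beta_\kappa$. The statements from [B1] are quoted from memory, and no proof below depends on them.

### New results

Call $a\ge0$ *admissible* if there is an even entire function $E$ with
$$E(0)=1,\qquad|E(w)|\le\big|e^{aw-2w^3/3}\big|\quad(\operatorname{Re}w\ge0).\tag{3}$$
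Let $a_*$ be the infimum of the admissible numbers. Every $a>a_*$ is admissible. Lemma 1 shows that $0.2<a_*<1.02$.

**Theorem 1.** *We have $\beta_\kappa=2\kappa-(a_*+o(1))(\kappa/3)^{1/3}$. More precisely, fix $a\ge0$, let $\kappa$ be sufficiently large, and put $s=2\kappa-a(\kappa/3)^{1/3}$.*

*(i) If $a>a_*$, $g$ is $\kappa$-regular and $z$ is large, then no lower-bound sieve of level $z^s$ has a positive main term.*

*(ii) If $a<a_*$, $g$ has dimension $\kappa$ and $z$ is large, then some lower-bound sieve of level $z^s$ with $|\lambda_d|\le1$ has main term $\gg_\kappa V(z)$.*

Part (i) places no restriction on the size of the weights. By Farkas' lemma, it gives nonnegative weights on the integers $1<n\mid P(z)$ such that the multiples of each $d\mid P(z)$ with $d\le z^s$ have total weight exactly $g(d)$. This sequence has no remainders up to level $z^s$, and no element of it survives the sieve.

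**Theorem 2.** *For every $\kappa>0$ we have $\beta_\kappa\ge2\kappa-(3\pi^2\kappa/4)^{1/3}$.*

**Theorem 3.** *As $R\to\infty$, we have $v_R=R/2+(a_*/2+o(1))(R/2)^{1/3}$.*

We do not obtain a closed form for $a_*$ or a rate for the $o(1)$ terms.

### Method

Ait-Haddou [A] identified the optimal step size of certain ODE solvers with the threshold at which a Poisson measure has a positive quadrature with integer nodes in a given range. He bounded this threshold using Farkas duality with polynomials that are nonnegative at integers, and by testing quadratures on squares built from Poisson–Charlier polynomials.

We apply this idea in many variables, with the origin as the forbidden node. Testing on a whole family of squares forces a limit of such quadratures to be described by a function satisfying (3).

The linear-programming view of sieves, the grouping of primes by size, and the parity twist used in Section 3 go back to Selberg [S]; see also [B2, §2].

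## 2. The constant $a_*$

Put $\Phi(\xi)=a\xi+2\xi^3/3$, so that $e^{aw-2w^3/3}=e^{i\Phi(\xi)}$ at $w=i\xi$. In (3) we may replace $E(w)$ by $\frac12(E(w)+\overline{E(\bar w)})$. We may therefore assume that $E$ is real on both axes.

**Lemma 1.** $0.2<a_*<1.02$.

*Proof.* The maximum of $|\mathrm{Ai}|$ on $\mathbb R$ is attained at $-a_1$, where $a_1=1.01879\ldots$. Also $|\mathrm{Ai}(\zeta)|\ll|\exp(-\frac23\zeta^{3/2})|$ for $|\arg\zeta|\le\pi$.

Take $E(w)=\mathrm{Ai}(w^2-a_1)/\mathrm{Ai}(-a_1)$. Then $E(w)e^{-a_1w+2w^3/3}$ is bounded in the right half-plane and has modulus at most 1 on its boundary. By Phragmén–Lindelöf, $a_1$ is admissible.

Conversely, let $E$ satisfy (3), and put $H(w)=E(w)e^{-aw+2w^3/3}$. Then $H(\sigma)=1-a\sigma+O(\sigma^2)$. Apply Poisson's formula to $1-\operatorname{Re}H$ at $\sigma>0$, divide by $\sigma$, and let $\sigma\downarrow0$. This gives
$$a=\frac2\pi\int_0^\infty\frac{1-E(i\xi)\cos\Phi(\xi)}{\xi^2}\,d\xi\ge\frac1\pi\int_0^\infty\frac{\sin^2\Phi(\xi)}{\xi^2}\,d\xi.$$
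Substitute $x=\Phi(\xi)$. Since $\xi\Phi'(\xi)\le3x$ and $\xi\le(3x/2)^{1/3}$,
$$a\ge\frac{(2/3)^{1/3}}{3\pi}\int_0^\infty\frac{\sin^2x}{x^{4/3}}\,dx=\frac{\sqrt3\,\Gamma(2/3)}{2\pi\,6^{1/3}}=0.205\ldots\qquad\square$$

**Lemma 2.** *Let $a>a_*$. There is a function $\psi$, analytic for $\operatorname{Re}w>0$, and continuous and $O((1+|w|)^{-4})$ for $\operatorname{Re}w\ge0$, such that*
$$b(y)=\frac1{2\pi}\int_{\mathbb R}e^{iy\xi}e^{i(a\xi-\xi^3/3)}\psi(i\xi)\,d\xi$$
*is real and satisfies $b(0)=1$, $b'(0)<0$, $|b(y)|<1$ for $y>0$, and $b(y)\to0$ as $y\to\infty$.*

*Proof.* Choose $\delta>0$ such that $a-6\delta$ is admissible, with corresponding function $E$. Define an entire function $b$ by
$$b(-\zeta^2)=E(\zeta)\Big(\frac{\sinh\delta\zeta}{\delta\zeta}\Big)^6.$$
It is real on $\mathbb R$. It has the four listed properties because $|E(i\xi)|\le1=E(0)$. Moreover
$$|b(-\zeta^2)|\ll(1+|\zeta|)^{-6}\big|e^{a\zeta-2\zeta^3/3}\big|\qquad(\operatorname{Re}\zeta\ge0).$$
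Hence $B(w)=\int_{\mathbb R}b(y)e^{-wy}dy$ is continuous for $\operatorname{Re}w\ge0$ and analytic in the interior. Put $\psi(w)=B(w)e^{-aw-w^3/3}$. By Fourier inversion, it remains only to bound $\psi$.

Let $w=\sigma+i\tau$. By symmetry we may assume $\tau\ge0$. Substituting $y=-\zeta^2$ gives
$$B(w)=-2\int\zeta\,b(-\zeta^2)e^{w\zeta^2}d\zeta$$
along the path $+\infty\to0\to i\infty$. Move this path to $+\infty+i\tau\to i\tau\to i\infty$.

On the horizontal part, $\zeta=w+r$ with $r\ge-\sigma$, and
$$a\zeta+w\zeta^2-\tfrac23\zeta^3=(aw+\tfrac13w^3)+ar-wr^2-\tfrac23r^3.$$
Here $\sigma r^2+\frac23r^3\ge\frac13|r|^3$ and $(1+|\zeta|)^{-1}\le(1+|r|)/(1+|w|)$. So this part contributes $O((1+|w|)^{-5})$ to $\psi$.

On the vertical part, $\zeta=i\xi$ with $\xi\ge\tau$. The same exponential has modulus
$$e^{-\sigma\xi^2}\le e^{-\sigma\tau^2}\le e^{-\sigma^3/3}\big|e^{aw+w^3/3}\big|.$$
So this part contributes $O((1+\tau)^{-4}e^{-\sigma^3/3})=O((1+|w|)^{-4})$. $\square$

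## 3. The obstruction

A *Poisson model* consists of finitely many sizes $t_j\in(0,1]$ and intensities $v_j>0$. For vectors $n=(n_j)$ of nonnegative integers, put
$$|n|=\sum_jn_j,\qquad\mu(n)=\prod_j\frac{v_j^{n_j}}{n_j!},\qquad\mu(\Theta)=\sum_n\Theta(n)\mu(n).$$
Note that $\mu(0)=1$. Let $\mathcal P_s$ be the real span of the monomials $n^k$ with $t\cdot k\le s$. It is also spanned by the products $\binom nk=\prod_j\binom{n_j}{k_j}$ with $t\cdot k\le s$.

A *sieve polynomial* is a polynomial $\Theta$ with $\Theta(0)=1$ and $\Theta(n)\le0$ for $n\ne0$.

**Lemma 3.** *Assume one of the following.*

*(a) A lower-bound sieve of level $z^s$ has a positive main term. Put $t_p=\log p/\log z$ and $U(w)=\prod_{p<z}(1+g(p)e^{-wt_p})$.*

*(b) A sieve polynomial $\Theta\in\mathcal P_s$ has $\mu(\Theta)>0$. Put $U(w)=\exp\sum_jv_je^{-wt_j}$.*

*Then there is a finite sum $L(w)=\sum_{0\le u\le s}\ell_ue^{-uw}$ with real coefficients such that, for $\operatorname{Re}w\ge0$,*
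$$F(w):=\frac{L(w)}{U(w)}=1+\sum_{u>0}c_ue^{-uw},\qquad c_u\in\mathbb R,\quad\sum_{u>0}|c_u|<1.$$

*Proof.* (a) By (1) we have $\theta(1)>0$, and we rescale so that $\theta(1)=1$. Then $\sum_{n>1}|\theta(n)|h(n)<1$.

Equation (1) is an algebraic identity in the numbers $g(p)$. Replace each $g(p)$ by $-g(p)e^{-wt_p}$. The left side becomes a sum $L(w)$ of the required form, and $V(z)$ becomes $U(w)$. The number $h(p)$ becomes $\sum_{k\ge1}(-g(p))^ke^{-kwt_p}$, whose coefficients have absolute sum $h(p)$. The claim follows.

(b) If $\Theta=\sum_k\Lambda_k\binom nk$, then $\mu(\Theta)=e^{\sum v_j}\sum_k\Lambda_k\mu(k)$. Replace each $v_j$ by $-v_je^{-wt_j}$ in this identity, and use $\sum_{n\ne0}|\Theta(n)|\mu(n)<1$. $\square$

In both cases $1/U$ is bounded and analytic for $\operatorname{Re}w\ge0$. We normalize arguments by $\arg U(0)=0$. If $g$ is $\kappa$-regular, then as $z\to\infty$,
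$$-\arg U(i\eta)\to\kappa\,\mathrm{Si}(\eta)=\kappa\int_0^1\frac{\sin\eta t}t\,dt,\tag{4}$$
locally uniformly in $\eta$. Indeed, $\sum_{p<z}g(p)t_p\delta_{t_p}$ converges weakly to $\kappa\,dt$ on $[0,1]$, and $-\arg(1+ge^{-i\alpha})=g\sin\alpha+O(g^2|\alpha|)$ for $g\le\frac12$. The error terms, and the finitely many primes with $g(p)>\frac12$, contribute $o(1)$.

**Proof of Theorem 2.** Suppose a $\kappa$-regular density has sieves of level $z^s$ with positive main term for arbitrarily large $z$.

The function $e^{-sw}L(-w)/L(w)$ is bounded and analytic for $\operatorname{Re}w\ge0$, and has modulus 1 on the imaginary axis. So its modulus is at most 1 in the half-plane. By the Cauchy–Riemann equations, its argument at $i\eta$ is nonincreasing in $\eta$. Therefore, for $\eta>0$,
$$-s\eta-2\arg U(i\eta)-2\arg F(i\eta)\le0.$$
Since $|F-1|<1$, we have $|\arg F|<\pi/2$. By (4),
$$s\ge\frac{2\kappa\,\mathrm{Si}(\eta)-\pi}\eta\ge2\kappa-\frac{\kappa\eta^2}9-\frac\pi\eta.$$
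Take $\eta^3=9\pi/(2\kappa)$. $\square$

**Proof of Theorem 1(i).** Fix $a>a_*$ and put $N=(\kappa/3)^{1/3}$. Suppose the assertion fails along a sequence $\kappa\to\infty$. For each such $\kappa$, choose a counterexample with $z$ so large that the error in (4) is at most $1/\kappa$ for $|\eta|\le1$. Then, for fixed $\xi$,
$$-\arg U(i\xi/N)=\kappa\xi/N-\xi^3/6+o(1).\tag{5}$$
Since $s=2\kappa-aN$, the unimodular function
$$J(\xi)=e^{-is\xi/N}\,U(-i\xi/N)/U(i\xi/N)$$
tends pointwise to $e^{i(a\xi-\xi^3/3)}$. With $\psi$ from Lemma 2, put
$$b_\kappa(y)=\operatorname{Re}\frac1{2\pi}\int_{\mathbb R}e^{iy\xi}J(\xi)\psi(i\xi)\,d\xi.$$
By dominated convergence, $b_\kappa\to b$ and $b_\kappa'\to b'$ uniformly on $\mathbb R$. So for large $\kappa$ we have $b_\kappa(0)>0$ and $|b_\kappa(y)|\le b_\kappa(0)$ for all $y\ge0$.

On the other hand, Lemma 3 gives
$$b_\kappa(0)+\sum_{u>0}c_ub_\kappa(u/N)=\operatorname{Re}\frac1{2\pi i}\int_{-i\infty}^{i\infty}\frac{e^{-sw/N}L(-w/N)}{U(w/N)}\,\psi(w)\,dw.$$
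The fraction is bounded and analytic in the right half-plane, so the integral vanishes. This contradicts $\sum|c_u|<1$. $\square$

Equation (5) also holds for the Poisson model with one size $t=1$ and intensity $v=\kappa$, if we take $N=\kappa^{1/3}$. The same proof therefore gives the following.

**Corollary 4.** *In this one-size model, if $a>a_*$ and $v$ is large, then no sieve polynomial of degree at most $2v-av^{1/3}$ has $\mu(\Theta)>0$.*

## 4. Positive quadratures that avoid the origin

We use two families of Poisson models, indexed by $\kappa\to\infty$.

- **(A)** $m=1$, with one size $t=1$ and intensity $v=\kappa$.
- **(B)** $m=\lceil\kappa^2\rceil$, with $t_j=j/m$ and $v_j=\kappa/(j-1)$ for $2\le j\le m$.

Put $M_k=\sum_jv_jt_j^k$ and $N=M_3^{1/3}$. For fixed $k\ge1$, we have $M_k=\kappa$ in (A) and $M_k=\kappa/k+o(1)$ in (B). In both families,
$$\sum_jv_j(1-\cos\eta t_j)\gg\kappa\min(\eta^2,1)\qquad(0\le\eta\le\pi m).\tag{6}$$
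For $\eta\le\pi$ this follows from $1-\cos x\ge2x^2/\pi^2$. For $\pi\le\eta\le\pi m$ in (B), the sum is at least
$$\frac\kappa m\Big(m-1-\frac1{\sin(\eta/2m)}\Big)\ge\Big(1-\frac2\pi-o(1)\Big)\kappa.$$

**Proposition 5.** *Fix $a\ge0$ and put $S=M_1-aN/2$. Suppose that, along a sequence $\kappa\to\infty$ in (A) or (B), there are positive measures $\nu$ on the nonnegative integer vectors with*
$$\nu(0)\le1/\kappa,\qquad\nu(\Theta)=\mu(\Theta)\quad(\Theta\in\mathcal P_{2S+3}).$$
*Then $a$ is admissible.*

The proof occupies the rest of this section. To a vector $n$ we attach the coordinates
$$r=|n|,\qquad\varepsilon=(-1)^r,\qquad x=\xi^2=\frac{rN^2}{M_2}\ \ (\xi\ge0),\qquad y=\frac{t\cdot n}N.$$
Both $x$ and $y$ lie in $\mathcal P_1$, and $0\le y\le xM_2/M_3\le2x$ for large $\kappa$. We also put $Z=\sqrt{2\pi}\,N/(\pi^2\sqrt{M_2})$.

Let $\mathcal D$ be the space of real smooth functions on $\mathbb R$ with compact support in $(0,\infty)$, and let $f_0(u)=\max(u,0)$. Write $\hat f(w)=\int_0^\infty f(u)e^{-wu}du$, with $\hat f_0(w)=w^{-2}$ by continuation. Implied constants may depend on $a$ and $f$.

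### Step 1. Test polynomials

Define the Poisson–Charlier polynomials $C_k$ by
$$G(n,\omega)=\prod_je^{-v_j(1-\omega_j)}(1-\omega_j)^{n_j}=\sum_kC_k(n)\omega^k.$$
Then $C_k\in\mathcal P_{t\cdot k}$.

Let $X_j$ be independent Poisson variables with means $v_j$. Put $T=t\cdot X$, which has mean $M_1$ and variance $M_2$. The generating function satisfies
$$\sum_n\mu(n)G(n,\omega)G(n,\omega')=\prod_je^{v_j(\omega_j\omega'_j-1)}.$$
Comparing coefficients here and in the definition of $G$ gives
$$C_k(0)=\mathbb P(X=k),\qquad\mu(C_kC_l)=\delta_{kl}\,\mathbb P(X=k),\qquad C_k(n+e_j)=C_k(n)-C_{k-e_j}(n).$$

For $f\in\mathcal D\cup\{f_0\}$, put $\tilde f(u)=f((S-u)/N)$ and
$$Q_f=\sum_k\tilde f(t\cdot k)\,C_k\in\mathcal P_S.$$
Let $\Delta_j\tilde f(u)=\tilde f(u)-\tilde f(u+t_j)$. Replacing $n$ by $n+e_j$ in $Q_f$ replaces $\tilde f$ by $\Delta_j\tilde f$. Also $\mu(n_j\Theta)=v_j\,\mu(\Theta(\cdot+e_j))$. Hence, for $\ell\ge0$,
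$$\mu\big(r(r-1)\cdots(r-\ell+1)\,Q_f^2\big)=\sum_{j_1,\dots,j_\ell}v_{j_1}\cdots v_{j_\ell}\,\mathbb E\big[(\Delta_{j_1}\cdots\Delta_{j_\ell}\tilde f(T))^2\big].\tag{7}$$

For $f\in\mathcal D$, the iterated difference is $O(t_{j_1}\cdots t_{j_\ell}N^{-\ell})$ and is supported in an interval of length $O(N)$. Esseen's concentration inequality and (6) give
$$\sup_u\mathbb P(u\le T\le u+1)\ll\int_{-1}^1|\mathbb Ee^{i\eta T}|\,d\eta\ll\kappa^{-1/2}.$$
So (7) is $O((M_2/N^2)^\ell Z)$. Since $M_2/N^2\to\infty$, it follows that
$$\nu(x^\ell Q_f^2)=\mu(x^\ell Q_f^2)\ll Z\qquad(f\in\mathcal D,\ 0\le\ell\le3).\tag{8}$$

Now take $f=f_0$, which corresponds to Selberg's $\Lambda^2\Lambda^-$ weights. We have $0\le\Delta_j\tilde f_0\le t_j/N$. By (7) and the identity $\mathbb E[X_j\tilde f_0(T)]=v_j\mathbb E\tilde f_0(T+t_j)$,
$$\mu(rQ_{f_0}^2)\le\frac1N\sum_jv_jt_j\,\mathbb E\Delta_j\tilde f_0(T)=\frac1N\mathbb E\big[(M_1-T)\tilde f_0(T)\big].$$
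Also $\mu(Q_{f_0}^2)=N^{-1}\mathbb E[(S-T)\tilde f_0(T)]$. Subtracting gives
$$\mu\big((r-1)Q_{f_0}^2\big)\le\tfrac a2\,\mathbb E\tilde f_0(T).$$
Since $S\le M_1$, we have $0\le Q_{f_0}(0)=\mathbb E\tilde f_0(T)\le\sqrt{M_2}/N$. The hypotheses on $\nu$ now give
$$\frac{N^2}{M_2}\sum_{n\ne0}(r-1)Q_{f_0}(n)^2\nu(n)\le\frac{aN}{2\sqrt{M_2}}+\frac1\kappa\ll Z.\tag{9}$$

### Step 2. Pointwise asymptotics

Put $t^n=\prod_jt_j^{n_j}$ and
$$I_r=\int_0^\infty\eta^re^{-M_2\eta^2/2}d\eta,\qquad A(n)=\frac N\pi\,t^nI_r,\qquad\varphi(\xi,y)=\frac{\xi^3}6-\frac{(a+y)\xi}2.$$
We claim that, for $f\in\mathcal D\cup\{f_0\}$,
$$Q_f(n)=A(n)\Big(\operatorname{Re}\big[i^r\hat f(i\xi)e^{i\varphi(\xi,y)}\big]+o(1)\Big),\tag{10}$$
uniformly over all $n$ whose coordinate $\xi$ lies in a fixed compact subset of $(0,\infty)$. For such $n$ we have $r\asymp\kappa^{1/3}$.

Write $G_\eta=G(n,(e^{-i\eta t_j})_j)$. Explicitly,
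$$G_\eta=\exp\Big(-\sum_jv_j(1-e^{-i\eta t_j})\Big)\,i^re^{-i\eta\,t\cdot n/2}\prod_j\big(2\sin(\eta t_j/2)\big)^{n_j}.$$
Laplace inversion gives
$$Q_f(n)=\frac N\pi\operatorname{Re}\int_0^\infty\hat f(iN\eta)e^{i\eta S}G_\eta\,d\eta.$$
For $f_0$, one inverts on a line to the right of the imaginary axis and then moves the line to the axis. This is allowed because the factor coming from $G$ vanishes to order $r\ge2$ at the origin. In all cases $|\hat f(iu)|\ll u^{-2}$.

Put $\eta_1=\kappa^{-3/10}$ and split the integral into three ranges.

*The range $0\le\eta\le\eta_1$.* Here $\kappa\eta^4$ and $r\eta^2$ are $o(1)$. Taylor expansion gives, uniformly,
$$e^{i\eta S}G_\eta=(1+o(1))\,i^r\,t^n\eta^re^{-M_2\eta^2/2}\,e^{i\varphi(N\eta,y)}.$$
Under the probability density $\eta^re^{-M_2\eta^2/2}/I_r$, the variable $(N\eta)^2$ is distributed as $x\chi^2_{r+1}/r$. So $N\eta-\xi\to0$ in probability, and $(N\eta)^{-2}$ has bounded second moment. Since $N\eta_1\to\infty$, this range contributes the right side of (10).

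*The range $\eta_1\le\eta\le\pi m$.* By (6), $|G_\eta|\le t^n(\pi m)^re^{-c\kappa^{2/5}}$ for some $c>0$. Both $(\pi m)^{r+1}$ and $1/I_r$ are $\exp O(\kappa^{1/3}\log\kappa)$. So this range contributes $o(A(n))$.

*The range $\eta\ge\pi m$.* The preceding estimates give $\int_0^{\pi m}|G_\eta|\,d\eta\ll t^nI_r$. The function $|G_\eta|$ is even and $2\pi m$-periodic. So this range contributes $\ll A(n)\sum_{k\ge1}(Nmk)^{-2}=o(A(n))$.

This proves (10). Squaring it gives $Q_f^2=A^2(q_f+o(1))$, where
$$q_f(\varepsilon,\xi,y)=\tfrac12|\hat f(i\xi)|^2+\tfrac\varepsilon2\operatorname{Re}\big[\hat f(i\xi)^2e^{2i\varphi(\xi,y)}\big]\ge0.$$
For $f\in\mathcal D$ we have $\widehat{f'}(i\xi)=i\xi\hat f(i\xi)$. Hence the oscillating terms cancel in the combination
$$xq_f+q_{f'}=\xi^2|\hat f(i\xi)|^2.\tag{11}$$

### Step 3. The limit of the quadratures

Let $\Omega=\{(\varepsilon,\xi,y):\varepsilon=\pm1,\ \xi>0,\ 0\le y\le2\xi^2\}$. Let $\rho_\kappa$ and $\rho^0_\kappa$ be the images on $\Omega$ of the measures $Z^{-1}A^2\nu$ and $Z^{-1}A^2\mu$, restricted to $n\ne0$.

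We first find the limit of $\rho^0_\kappa$. We have $I_r=2^{(r-1)/2}\Gamma(\frac{r+1}2)M_2^{-(r+1)/2}$. By the multinomial theorem and Stirling's formula, the layer $|n|=r$ has mass
$$Z^{-1}\Big(\frac N\pi\Big)^2I_r^2\,\frac{M_2^r}{r!}\sim\frac N{2\sqrt{rM_2}}.$$
This is asymptotic to the spacing between consecutive values of $\xi$.

Within this layer, $t\cdot n$ is distributed as a sum of $r$ independent variables, each equal to $t_j$ with probability $v_jt_j^2/M_2$. So $y$ has mean $x$ and variance at most $r/N^2=o(1)$. Therefore $\rho^0_\kappa$ converges vaguely to the measure $\rho^0$ on $\{y=\xi^2\}$ that equals $\frac12d\xi$ for each sign $\varepsilon$.

Given a compact range of $\xi$, a narrow bump $f\in\mathcal D$ has $\hat f(i\xi)\ne0$ throughout it. By (11), $A^2\ll xQ_f^2+Q_{f'}^2$ on that range. So by (8) the measures $\rho_\kappa$ are bounded on compact sets. Pass to a subsequence along which $\rho_\kappa\to\rho$ vaguely.

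We claim that
$$\int Wq_f\,d\rho=\int Wq_f\,d\rho^0\qquad\text{for }f\in\mathcal D,\ W\in\{x,\ x^2,\ (y-x)^2\}.\tag{12}$$
Indeed, $\nu(WQ_f^2)=\mu(WQ_f^2)$. Outside $\delta\le x\le1/\delta$ we have $0\le W\le\delta(1+x^3)$. By (8), that region contributes $O(\delta Z)$ to each side. Insert a continuous compactly supported cutoff equal to 1 on $\delta\le x\le1/\delta$, divide by $Z$, and apply (10). Letting $\kappa\to\infty$ and then $\delta\to0$ proves (12).

Take $W=(y-x)^2$ in (12), for both $f$ and $f'$. The right sides vanish, and by (11) we have $q_f+q_{f'}>0$ wherever $\hat f(i\xi)\ne0$. So $\rho$ is supported on $\{y=\xi^2\}$. On this set $2\varphi=-\Phi(\xi)$.

Next add (12) for the pair $(x^2,f)$ to (12) for the pair $(x,f')$. By (11),
$$\int\xi^4|\hat f(i\xi)|^2d\rho=\int_0^\infty\xi^4|\hat f(i\xi)|^2d\xi.$$
Applying this also to $f+f(\cdot-u)$ shows that it remains true with an extra factor $\cos u\xi$, for every $u\ge0$. Finite measures on $(0,\infty)$ are determined by their cosine transforms. Varying $f$, we conclude that the $\xi$-marginal of $\rho$ is Lebesgue measure.

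Hence there is a real measurable function $\gamma$ with $|\gamma|\le1$ such that, for each sign $\varepsilon$,
$$d\rho=\tfrac12(1-\varepsilon\gamma(\xi))\,d\xi\qquad\text{on }\{y=\xi^2\}.$$
Now (12) with $W=x$ reads
$$\int_0^\infty\gamma(\xi)\,\xi^2\operatorname{Re}\big[\hat f(i\xi)^2e^{-i\Phi(\xi)}\big]d\xi=0\qquad(f\in\mathcal D).\tag{13}$$

All terms in (9) are nonnegative. Restricting (9) to compact sets and using (10) therefore gives $\int xq_{f_0}\,d\rho<\infty$. Since $q_{f_0}=(1+\varepsilon\cos\Phi)/(2\xi^4)$ on the support of $\rho$, this says that
$$\int_0^\infty\frac{1-\gamma(\xi)\cos\Phi(\xi)}{\xi^2}\,d\xi<\infty.\tag{14}$$

### Step 4. The entire function

Extend $\gamma$ evenly to $\mathbb R$, and put $H(i\xi)=\gamma(\xi)e^{-i\Phi(\xi)}$. Polarize (13), and let one of the two test functions tend to the unit mass at 0. This gives
$$\int_{\mathbb R}H(i\xi)\,\xi^2\hat f(i\xi)\,d\xi=0\qquad(f\in\mathcal D).$$
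Applying this to translates of $f$, we see that $u\mapsto\int H(i\xi)\hat f(i\xi)e^{-iu\xi}d\xi$ has zero second derivative for $u\ge0$. It tends to 0 at infinity by the Riemann–Lebesgue lemma, so it vanishes. Thus $\int H(i\xi)\hat f(i\xi)\,d\xi=0$ for all $f\in\mathcal D$.

In other words, the distributional Fourier transform of the bounded function $H(i\xi)$ vanishes on $(0,\infty)$. By the standard characterization of $H^\infty$, its Poisson extension $H(w)$ is analytic for $\operatorname{Re}w>0$, with $|H|\le1$.

Put $E(w)=H(w)e^{aw-2w^3/3}$ for $\operatorname{Re}w>0$, and $E(w)=E(-w)$ for $\operatorname{Re}w<0$. This function is bounded on bounded sets. Since $\gamma$ is even, it has the same boundary values $\gamma(\xi)$ almost everywhere from both sides of the imaginary axis. By Morera's theorem and dominated convergence, it extends to an even entire function.

Finally, $\gamma(\xi)=E(i\xi)$ almost everywhere, so (14) forces $E(0)=1$. Thus (3) holds, and Proposition 5 is proved. $\square$

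## 5. From quadratures to sieves

**Lemma 6.** *Fix $0\le a<a_*$. For large $\kappa$, each of the models (A) and (B) has a sieve polynomial $\Theta\in\mathcal P_{2M_1-aN+4}$ with $\mu(\Theta)>1/\kappa$.*

*Proof.* Put $s_1=2M_1-aN+4$. In the finite-dimensional dual of $\mathcal P_{s_1}$, consider the segment $\{\mu-c\delta_0:0\le c\le1/\kappa\}$ and the closed convex cone generated by the evaluations $\delta_n$, $n\ne0$.

Suppose they meet. Then there are finitely supported positive measures $\nu_i$, with $\nu_i(0)\le1/\kappa$, that converge to $\mu$ as functionals on $\mathcal P_{s_1}$. Their masses are bounded, so a subsequence converges pointwise to a measure $\nu$.

For each monomial $n^k\in\mathcal P_{s_1-1}$, the numbers $\nu_i(|n|n^k)$ are bounded. By uniform integrability, $\nu(n^k)=\mu(n^k)$. So $\nu$ is a measure as in Proposition 5. Since $a$ is not admissible, this cannot happen for arbitrarily large $\kappa$.

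For large $\kappa$, the segment and the cone are therefore disjoint, and can be strictly separated. This gives $\Theta\in\mathcal P_{s_1}$ with $\Theta(n)\le0$ for $n\ne0$ and $\mu(\Theta)>c\,\Theta(0)$ for $0\le c\le1/\kappa$. Taking $c=0$ shows that $\Theta(0)>0$. Divide by $\Theta(0)$. $\square$

**Proof of Theorem 3.** If $v=R/2+(\alpha/2)(R/2)^{1/3}$ with $\alpha$ fixed, then $R=2v-(\alpha+o(1))v^{1/3}$. For large $R$, Lemma 6 for (A) gives a sieve polynomial of degree at most $R$ with $\mu(\Theta)>0$ when $\alpha<a_*$. Corollary 4 excludes one when $\alpha>a_*$. Since $\mu(\Theta)$ is nonincreasing in $v$ for every sieve polynomial, the theorem follows. $\square$

For the small primes we use the fundamental lemma of the sieve [FI, Lemma 6.8].

> Let $z_0\ge2$ and $m\ge9\kappa+1$. There are weights $\lambda^\pm_d$, supported on $d\mid P(z_0)$, $d\le z_0^m$, with $\lambda_1^\pm=1$ and $|\lambda_d^\pm|\le1$, whose divisor sums satisfy $\theta^-(n)\le0\le\theta^+(n)$ for $1<n\mid P(z_0)$. If the product in (2) is always at most $K_0(\log z_2/\log z_1)^\kappa$, then their main terms $V^\pm$ satisfy $|V^\pm-V(z_0)|\le e^{9\kappa-m}K_0^{10}V(z_0)$.

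**Proof of Theorem 1(ii).** Choose $a'$ with $a<a'<a_*$. For large $\kappa$, Lemma 6 applied to $a'$ in model (B) gives a sieve polynomial $\Theta\in\mathcal P_{s-2}$ with $\mu(\Theta)>1/\kappa$. Fix $\kappa$ and $\Theta$. Let $z$ be large and put $z_0=z^{1/m}$.

*Primes in $[z_0,z)$.* For $2\le j\le m$, let $B_j$ be the set of primes in $[z^{(j-1)/m},z^{j/m})$. For an integer $q\mid P(z)$, let $n_j(q)$ be the number of its prime factors in $B_j$. Put $\theta_1(q)=\Theta(n(q))$.

Expanding $\Theta$ in the basis $\binom nk$ shows that $\theta_1$ is the divisor sum of weights supported on $d\le z^{s-2}$ and bounded in terms of $\kappa$.

By (2), $h(p)\le K/\log p$. Hence, again by (2), for large $z$,
$$\sum_{p\in B_j}h(p)\le\kappa\log\frac j{j-1}+o(1)<v_j.$$
So the sum of $h(q)$ over the divisors $q$ of $P(z)/P(z_0)$ with $n(q)=n$ is at most $\mu(n)$, with equality for $n=0$. Since $\Theta(n)\le0$ for $n\ne0$, identity (1) shows that $\theta_1$ has main term
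$$V_1\ge\frac{V(z)}{V(z_0)}\,\mu(\Theta)\ge\frac{V(z)}{\kappa V(z_0)}.$$

*Primes below $z_0$.* Sift the primes below $\log\log z$ by exact inclusion–exclusion. This multiplies the level by at most $z$. On the remaining primes, the fundamental lemma applies with $K_0=2$ once $z$ is large.

We obtain upper and lower sieves $\theta^\pm$ for the primes below $z_0$, of level $z^2$ and with weights bounded by 1. Their main terms satisfy
$$V^+\ge V(z_0),\qquad V^+-V^-\le2^{11}e^{9\kappa-m}V(z_0).$$

*Composition.* Put $\theta=\theta^+\theta_1-(\theta^+-\theta^-)$. If $q$ has no prime factor below $z_0$, then $\theta(q)=\theta_1(q)$. Otherwise $\theta(q)\le\theta^-(q)\le0$, because $\theta^+\ge0$ and $\theta_1\le1$. So $\theta$ defines a lower-bound sieve of level $z^s$, with weights bounded in terms of $\kappa$.

By (2), $V(z_0)\le2m^\kappa V(z)$ for large $z$. The main term of $\theta$ is therefore
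$$V^+V_1-(V^+-V^-)\ge\Big(\frac1\kappa-2^{12}m^\kappa e^{9\kappa-m}\Big)V(z)\ge\frac{V(z)}{2\kappa},$$
since $m=\lceil\kappa^2\rceil$ and $\kappa$ is large. Dividing the weights by a constant depending on $\kappa$ gives $|\lambda_d|\le1$.

This proves (ii). Together with (i), it gives the asymptotic formula for $\beta_\kappa$. $\square$
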